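\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\sSp}{sSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dist}{dist}
\def\rr{\mathrm{r}}
\def\ur{\mathrm{ur}}
\def\an{\mathrm{an}}
\def\rig{\mathrm{rig}}
\def\urig{\mathrm{urig}}
\def\red{\mathrm{red}}
\def\dR{\mathrm{dR}}
\def\sO{\mathcal{O}}
\def\hO{\widehat{\mathcal{O}}}
\def\OB{\mathcal{O}\mathbb{B}}
\def\sA{\mathcal{A}}
\def\sB{\mathcal{B}}
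\def\sE{\mathcal{E}}
\def\sF{\mathcal{F}}
\def\sK{\mathcal{K}}
\def\sN{\mathcal{N}}
\def\sQ{\mathcal{Q}}
\def\sX{\mathcal{X}}
\def\bL{\mathbb{L}}
\def\bP{\mathbb{P}}
\def\bW{\mathbb{W}}
\def\bZ{\mathbb{Z}}
\def\bQ{\mathbb{Q}}
\def\bC{\mathbb{C}}
\def\fM{\mathfrak{M}}
\def\fU{\mathfrak{U}}
\def\fV{\mathfrak{V}}
\def\fY{\mathfrak{Y}}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\ol}[1]{\overline{#1}}

\begin{document}

\title{$p$-adic period maps are uniformly rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berthelot's generic fiber functor has more morphisms in its target than admissible blowups can account for, because analytic functions on an open disc may be unbounded. We show that over a $p$-adic field, this defect disappears for morphisms to Shimura varieties, to smooth varieties with a quasi-finite geometric period map and to Rapoport-Zink spaces. In particular, a polarized abelian scheme with level structure on the generic fiber of a reduced flat affine formal scheme $\Spf\ul{A}$ of formally finite type, such as an open polydisc, is defined over $\ul{A}[1/p]$. There is no condition on $p$, on the ramification of the field or on the reduction type. The proof rests on a three circles theorem for the Hodge-Tate norms of a de Rham local system, with a constant that depends only on the ground field and the Hodge numbers.
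\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a $p$-adic field, by which we mean a complete discretely valued field of characteristic zero with perfect residue field $k$ of characteristic $p$. Let $R$ be its valuation ring, and let $\pi$ be a uniformizer. By a theorem of Raynaud, a morphism between the generic fibers of two flat formal $R$-schemes of topologically finite type extends to an admissible blowup of its domain.

Deformation spaces and formal completions along subvarieties of a special fiber are usually not of topologically finite type. They are of \emph{formally finite} (ff) type, that is, they are described by quotients $\ul{A}$ of rings
\[
R[[S_1,\ldots,S_m]]\langle T_1,\ldots,T_n\rangle\;.
\]
Berthelot has attached a rigid generic fiber $\fY^\rig$ to every formal scheme $\fY$ of locally ff type, cf.\ \cite{dJ} Section 7, but Raynaud's theorem fails for his functor. The generic fiber of $\Spf R[[S]]$ is the open unit disc, and a morphism from this disc to the projective line may take a value infinitely often. It then has no formal model of ff type.

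Kappen \cite{Kap} introduced \emph{uniformly rigid spaces} in order to exclude such morphisms. These spaces are glued from the spectra $\sSp A$ of the \emph{semi-affinoid} algebras $A=\ul{A}[1/\pi]$. A uniformly rigid space $Y$ has an underlying rigid space $Y^\rr$, with $(\sSp A)^\rr=(\Spf\ul{A})^\rig$, and the analytification of a variety $X$ has a canonical uniformly rigid structure $(X^\an)^\ur$. The functor $\rr$ is faithful, and the failure of Raynaud's theorem is reflected in the fact that it is not full. To apply the theory to a morphism that is given analytically, one has to know that it is uniformly rigid.

The purpose of this article is to prove that this is automatic for the moduli spaces that are governed by Hodge theory. We call a smooth quasi-projective $K$-variety \emph{period-finite} if some finite \'etale cover carries a de Rham $\bZ_p$-local system whose Griffiths line bundle is big on all subvarieties, cf.\ Definition \ref{positivedefi}. By Proposition \ref{examplesprop}, the following are period-finite:
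\begin{enumerate}
\item Shimura varieties of neat level, including those of exceptional type;
\item smooth quasi-projective bases of smooth projective families whose period map has discrete fibers.
\end{enumerate}

\begin{thm}[\ref{maincor}]\label{introthm}
Let $X$ be period-finite. For every reduced semi-affinoid $K$-algebra $A$, the natural map
\[
X(A)\longrightarrow\Hom((\sSp A)^\rr,X^\an)
\]
is bijective. For every reduced uniformly rigid $K$-space $Y$, the functor $\rr$ induces a bijection $\Hom(Y,(X^\an)^\ur)\cong\Hom(Y^\rr,X^\an)$.
\end{thm}

For instance, an analytic map from the open unit disc to $X$ meets a closed subvariety in finitely many points, unless it factors through that subvariety. In terms of formal geometry, Raynaud's description of morphisms is restored:

\begin{thm}[\ref{blowupcor}]
Let $X$ be period-finite, let $\sX$ be a projective $R$-scheme whose generic fiber contains $X$ as an open subscheme, and let $\fY$ be a reduced flat formal $R$-scheme of locally ff type. Every morphism $\fY^\rig\rightarrow X^\an$ extends to a morphism from an admissible blowup of $\fY$ to the $\pi$-adic completion of $\sX$.
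\end{thm}

Applied to moduli spaces, Theorem \ref{introthm} is an algebraization theorem over a base which in general is neither proper nor quasi-compact. No growth condition is imposed on the family.

\begin{thm}[\ref{abeliancor}]
Let $A$ be a reduced semi-affinoid $K$-algebra. A polarized abelian scheme on $(\sSp A)^\rr$ with a full level structure of level at least $3$ is induced by a unique such object on $\Spec A$. The same holds for smooth proper curves of genus at least $2$.
\end{thm}

We also treat a class of targets which are themselves Berthelot generic fibers, and which are usually not quasi-compact in either sense.

\begin{thm}[\ref{rzthm}]
Let $k=\ol{\mathbb{F}}_p$, let $\fM$ be a Rapoport-Zink space of EL or PEL type over $R$, and let $\fY$ be a normal flat formal $R$-scheme of locally ff type. Every morphism $\fY^\rig\rightarrow\fM^\rig$ extends to the normalization of an admissible blowup of $\fY$.
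\end{thm}

Let us explain the proof of Theorem \ref{introthm} for a morphism $f$ from the open unit disc to $X$. In projective coordinates, $f$ is given by analytic functions $g_i$ without a common zero, and we must show that they are bounded. The lattice in a de Rham local system induces a norm $\|\cdot\|$ on the Griffiths bundle, for which algebraic sections are bounded. Thus the $g_i$ can only grow if the norm of a certain section $\sigma$ of a power of that bundle decays along the Gauss points $\eta_r$, as $r$ tends to $1$. This is prevented by the inequality
\[
\|\sigma\|(\eta_{r_1})\,\leq\,c\cdot\|\sigma\|(\eta_{r_0})^{1-a}\cdot\|\sigma\|(\eta_{r_2})^{a}\qquad(r_1=r_0^{1-a}r_2^a)
\]
of Theorem \ref{circlesthm}. To prove it, we extract all $p$-power roots of the coordinate, which splits the Hodge-Tate filtration. The Griffiths bundle, which a priori is only a quotient of a trivial normed bundle on a perfectoid cover, then becomes a subbundle as well. Estimates of Ax and Tate show that at the Gauss points, the two resulting norms differ by a uniformly bounded factor. A general semi-affinoid space has no Noether normalization, but we construct one locally for Kappen's Grothendieck topology, and his theorem on coherent submodules allows us to glue.

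The closest earlier results concern punctured discs. Borel \cite{Bor} proved that holomorphic maps from punctured polydiscs to Shimura varieties extend to the Baily-Borel compactification. Over $p$-adic fields, this was shown by Oswal, Shankar, Zhu and Patel \cite{OSZ} for Shimura varieties of abelian type, together with a version for Rapoport-Zink spaces. Oswal and Pappas \cite{OP} treat local Shimura varieties. Bakker, Oswal, Shankar and Yao \cite{BOSY} treat all Shimura varieties for large $p$, as well as period images under a hypothesis of good reduction. In these theorems a morphism is extended across an analytic subset. The boundary of a Berthelot generic fiber lies in characteristic $p$ instead, and Theorem \ref{introthm} has no counterpart for the complex unit disc: the universal covering of a Shimura curve takes each of its values infinitely often. We know of no earlier proof of the theorem even for abelian surfaces over the open unit disc. The role played here by uniformly rigid structures resembles that of o-minimal structures in the definability theorem of Bakker, Klingler and Tsimerman \cite{BKT}.

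Several ingredients are adapted from the literature. The splitting of the Hodge-Tate filtration over a Kummer tower goes back to Faltings and Hyodo, cf.\ \cite{Hyo}. Norms on Hodge bundles defined by \'etale lattices are used by Pila, Shankar and Tsimerman \cite{PST} to construct heights. Lemma \ref{lazardlem} is a version with parameters of a theorem of Lazard \cite{Laz}, and the lifting argument in Theorem \ref{rzthm} is close to Louren\c{c}o's use of de Jong's extension theorem in \cite{Lou}.

In Section \ref{countersec} we show that Theorem \ref{introthm} fails for non-reduced $A$, in equal characteristic $p$, and for local systems without a lattice.

\tableofcontents

\section{Bounded morphisms}

We use the terminology of \cite{Kap}. Let $Y=\sSp A$ be a semi-affinoid $K$-space. The ring $A$ is excellent and Jacobson, the points of $Y^\rr$ are its maximal ideals, and $A$ and $Y^\rr$ have the same completed local rings. Morphisms from a rigid space $V$ to $Y^\rr$ correspond to $K$-homomorphisms $A\rightarrow\sO(V)$, cf.\ \cite{Kap} Sections 2.2 and 2.3.1. In particular, the functor $E\mapsto E^\rr:=E\otimes_A\sO_{Y^\rr}$ on finite $A$-modules is exact and faithful, and a finite $A$-algebra $B$ induces the finite morphism to $Y^\rr$ that is defined by $B^\rr$. We will need two deeper facts.
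\begin{enumerate}
\item A coherent submodule of $\sO_Y^n$ is associated to a submodule of $A^n$, cf.\ \cite{Kap} Corollary 3.6.
\item If $\ul{A}$ is a normal flat $R$-algebra of ff type, then $\ul{A}$ is the ring of functions on $(\Spf\ul{A})^\rig$ that are bounded by $1$, cf.\ \cite{dJ} 7.4.1.
\end{enumerate}
We refer to (ii) as de Jong's theorem. It shows that a normal $A$ is the ring of bounded functions on $Y^\rr$. Idempotents being bounded, $Y^\rr$ is connected if $A$ is a normal domain; it is then irreducible and of pure dimension.

\subsection{Criteria for boundedness}

\begin{defi}
Let $M$ be a quasi-projective $K$-scheme. A morphism $f\colon Y^\rr\rightarrow M^\an$ is called \emph{bounded} if it is induced by a $K$-morphism $\Spec A\rightarrow M$.
\end{defi}

The latter morphism is unique, as one sees on completed local rings. Let us fix an immersion of $M$ into $\bP^N_K$, with homogeneous coordinates $x_0,\ldots,x_N$.

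\begin{lem}\label{criterialem}
The morphism $f$ is bounded in each of the following cases.
\begin{enumerate}
\item The algebra $A$ is affinoid.
\item There is an admissible covering of $Y$ by semi-affinoid subdomains on which $f$ is bounded.
\item There is a finite injective homomorphism $A\rightarrow B$ such that the pullback of $f$ to $(\sSp B)^\rr$ is bounded.
\item The algebra $A$ is a domain, and there are $a_0,\ldots,a_N\in A$, not all zero, such that $a_if^*x_j=a_jf^*x_i$ for all $i$ and $j$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\sK$ be the kernel of $\sO_{Y^\rr}^{N+1}\rightarrow f^*\sO(1)$. If $f$ is bounded, then $\sK=E^\rr$ for a unique submodule $E\subseteq A^{N+1}$. Conversely, if such an $E$ exists, then $A^{N+1}/E$ is invertible, and it defines a morphism $\Spec A\rightarrow\bP^N_K$ that induces $f$ and factors through $M$; all of this is checked on the completed local rings at closed points. It thus suffices to find $E$.

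In case (i) it is given by Kiehl's theorem. In case (ii), the submodules attached to the members of the covering agree on overlaps, by uniqueness. They glue to a coherent submodule of $\sO_Y^{N+1}$, which is associated by Kappen's theorem. In case (iii), let $E_B\subseteq B^{N+1}$ be attached to the pullback of $f$. Since $\sO_{Y^\rr}\rightarrow B^\rr$ is injective, $\sK$ is the kernel of $\sO_{Y^\rr}^{N+1}\rightarrow(B^{N+1}/E_B)^\rr$, and we take $E=A^{N+1}\cap E_B$. In case (iv), nonzero elements of $A$ are not zero divisors in the stalks of $Y^\rr$. Hence the vector $(a_i)$ is locally the product of $(f^*x_i)$ with a non-zero-divisor, and we take the kernel of $(a_i)\colon A^{N+1}\rightarrow A$.
\end{proof}

\subsection{Local Noether normalization}

For $e\geq0$, a single variable $S$ and a system of variables $T=(T_1,\ldots,T_e)$, we write
\[
\Lambda\,=\,R[[S]]\langle T\rangle\,=\,R\langle T\rangle[[S]]\;,\qquad\Lambda_K=\Lambda[1/\pi]\;,\qquad P=(\sSp\Lambda_K)^\rr\;.
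\]
Thus $P$ is the product of the open unit disc with a closed unit polydisc.

\begin{prop}\label{noetherprop}
Let $A$ be a normal semi-affinoid domain. Then $\sSp A$ has an admissible covering by semi-affinoid subdomains $\sSp A'$ such that each $A'$ is either affinoid or a finite product of normal domains which are finite extensions of $\Lambda_K$, for some $e$.
\end{prop}
\begin{proof}
Let $d=\dim A$. All semi-affinoid subdomains are normal, and their local rings at closed points have dimension $d$. Let us blow up the biggest ideal of definition of a model of $A$. It suffices to treat the resulting charts $\Spf\ul{B}$. Such a chart has a principal ideal of definition $(t)$, so that $\ul{B}$ is a quotient of $R[[t]]\langle z_1,\ldots,z_n\rangle$.

The ring $\ol{B}=(\ul{B}/\pi)[1/t]$ is affinoid over $k((t))$. If it is zero, then $\pi$ generates an ideal of definition of $\ul{B}$, and $\ul{B}[1/\pi]$ is affinoid. Otherwise, Noether normalization (\cite{BGR} 6.1.2/1) yields elements $T_1,\ldots,T_e$ of $k[[t]]\langle z\rangle$ such that $k((t))\langle T\rangle\rightarrow\ol{B}$ is finite and injective. We lift them to $\ul{B}$. The $z_j$ are power-bounded in $\ol{B}$, so they are integral over $k[[t]]\langle T\rangle$, cf.\ \cite{BGR} 6.3.4. Hence there are monic polynomials $Q_j$ over $R[[t]]\langle T\rangle$ and an integer $m\geq0$ such that
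\begin{equation}\label{integraleq}
t^mQ_j(z_j)\in\pi\ul{B}\qquad(1\leq j\leq n)\;.
\end{equation}
A chain of primes of length $e$ in $\ol{B}$ can be prolonged in $\ul{B}$ by a maximal ideal, which contains $t$, and by a minimal prime, which does not contain $\pi$. So $\ul{B}$ has a local ring of dimension at least $e+2$. Inverting the non-zero-divisor $\pi$ lowers this dimension by one, and we see that $e+1\leq d$.

The semi-affinoid subdomains
\[
\{|t|^{m+2}\leq|\pi|\}\qquad\textup{and}\qquad\{|t|^{m+1}>|\pi|\}
\]
form an admissible covering of $\sSp\ul{B}[1/\pi]$, because the charts of the blowup in $(\pi,t^{m+2})$ refine it. The first one is affinoid. The second one has a flat model $\ul{A}'$, obtained by adjoining $u=\pi/t^{m+1}$ to $\ul{B}$ and completing along $(t,u)$. By (\ref{integraleq}) we have $Q_j(z_j)\in tu\ul{A}'$, so $\ul{A}'/(t,u)$ is finite over $k[T]$. Let us set $S=t+u$. Since $t^{m+2}=t^{m+1}S-\pi$, the ideal $(\pi,S)$ is an ideal of definition of $\ul{A}'$. The complete version of Nakayama's Lemma now shows that $\ul{A}'$ is finite over $\Lambda$. Every factor of the normal ring $\ul{A}'[1/\pi]$ has dimension $d\geq e+1=\dim\Lambda_K$, so the domain $\Lambda_K$ injects into it.
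\end{proof}

\subsection{Meromorphic functions on $P$}

For $0<r<1$, we let $\eta_r$ denote the Berkovich point of $P$ given by the Gauss norm
\[
\Bigl|\sum_jb_jS^j\Bigr|_r\,=\,\max_j|b_j|r^j\qquad(b_j\in K\langle T\rangle)\;.
\]
A function $g\in\sO(P)$ lies in $\Lambda_K$ if and only if the nondecreasing function $r\mapsto|g|_r$ is bounded.

\begin{lem}\label{lazardlem}
Let $c_0,\ldots,c_n$ be meromorphic functions on $P$, with $c_n=1$. There is a nonzero $g\in\sO(P)$ such that the $gc_i$ are analytic and such that their common zero locus has codimension at least $2$.
\end{lem}
\begin{proof}
Let $s_m=|\pi|^{1/m}$, and let $\Lambda_m$ be the affinoid algebra of $\{|S|\leq s_m\}\subseteq P$. This algebra is factorial, by R\"uckert's argument. Indeed, let us put $W=S^m/\pi$. The monomials of maximal norm in a nonzero element add up to $aS^j\Phi(W,T)$, where $a\in K^*$, where $0\leq j<m$ and where $\Phi\in R[W,T]$ has nonzero reduction. A suitable automorphism $T_i\mapsto T_i+W^{n_i}$ makes this reduction monic in $W$ up to a constant, so it makes the given element $S$-distinguished for the radius $s_m$. By Weierstrass preparation and division, $\Lambda_m$ is R\"uckert over the factorial ring $K\langle T\rangle$, and \cite{BGR} 5.2.5 applies.

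It follows that the ideal of common denominators of the $c_i$ in $\Lambda_m$ has a generator $g_m$, and that the $g_mc_i$ have no common prime factor. Since $\Lambda_{m+1}\rightarrow\Lambda_m$ is flat, $u_m=g_{m+1}/g_m$ is a unit in $\Lambda_m$. We adjust the $g_m$ inductively. After dividing $g_{m+1}$ by a unit of $K\langle T\rangle$, we have
\[
u_m=1+\sum_{j\geq1}b_jS^j\;,\qquad|b_j|s_m^j<1\;.
\]
For $j\leq m$ this gives $|b_j|<|\pi|^{-1}$, so $|b_j|\leq1$ because the valuation is discrete. The truncation of $u_m$ in degree $m$ is therefore a unit of $\Lambda$. After dividing $g_{m+1}$ by it, we have $u_m\equiv1$ modulo $S^{m+1}$. Then
\[
|u_m-1|_r\,\leq\,(r/s_m)^{m+1}\,\leq\,r^{m+1}|\pi|^{-2}\qquad(r\leq s_m)\;,
\]
so $\prod_{m\geq l}u_m$ converges to a unit of $\Lambda_l$ for every $l$. We take $g=\lim g_m$.
\end{proof}

\section{Hodge-Tate norms}

\subsection{The norm on the top line}\label{normsec}

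Let $V$ be a smooth rigid $K$-space. We recall some facts about sheaves on its pro-\'etale site from \cite{Sch} Section 6. Let $\hO$ be the completed structure sheaf, and let $\sB=\bigoplus_j\sB^j$ be the graded algebra $\gr\OB_\dR$. The sheaf $\sF=\gr^1\OB_\dR^+$ is the Faltings extension
\begin{equation}\label{faltingseq}
0\rightarrow\hO(1)\rightarrow\sF\rightarrow\hO\otimes\Omega^1_V\rightarrow0\;,
\end{equation}
and $\sB$ is obtained from the symmetric algebra of $\sF$ over $\hO$ by inverting $\hO(1)$. The connection on $\OB_\dR$ induces maps $\sB^j\rightarrow\sB^{j-1}\otimes\Omega^1_V$ with kernel $\hO(j)$.

All $\bZ_p$-local systems are assumed to be torsion free. Let $\bW$ be a de Rham $\bZ_p$-local system on $V$. The graded pieces $\sE^j=\gr^jD_\dR(\bW)$ are vector bundles, and the comparison isomorphism induces a graded isomorphism
\begin{equation}\label{compeq}
\Bigl(\bigoplus_j\sE^j\Bigr)\otimes_{\sO_V}\sB\,\cong\,\bW\otimes_{\bZ_p}\sB
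\end{equation}
that respects the graded connections. These constructions are \'etale local, and they commute with pullbacks, tensor products and duals, cf.\ \cite{Sch} Sections 7--8 and \cite{LZ} Theorem 3.9.

Let us say that $\bW$ has \emph{top line} $\sN$ in degree $w$ if $\sN=\sE^w$ is invertible and if $\sE^j=0$ for $j>w$. Then $\sN^{-1}$ is the lowest graded piece of $D_\dR(\bW^\vee)$. It is annihilated by the graded connection, so (\ref{compeq}) gives a map
\[
\sN^{-1}\longrightarrow\bW^\vee\otimes\hO(-w)\;.
\]
Let $x$ be a Berkovich point of $V$, and let $C$ be a completed algebraic closure of its completed residue field. A section of $\bW\otimes\hO(j)$ has a value in $\bW_x(j)\otimes C$. We give this space the maximum norm with respect to a $\bZ_p$-basis of $\bW_x(j)$. The norm is independent of the basis and Galois invariant.

\begin{defi}
The \emph{Hodge-Tate norm} on $\sN$ is given by $\|\sigma\|(x)=|\sigma^\vee(x)|^{-1}$, where $\sigma$ is a local generator of $\sN$ and where $\sigma^\vee$ is the dual generator of $\sN^{-1}$, viewed as a section of $\bW^\vee\otimes\hO(-w)$.
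\end{defi}

Here $\sigma^\vee(x)\neq0$, since $\sigma^\vee$ pairs to $1$ with the section $\sigma$ of $\bW\otimes\sB^w$. Hodge-Tate norms are compatible with pullbacks and tensor products.

\subsection{An estimate at Gauss points}

Let us fix $r\in\sqrt{|K^*|}$ with $r<1$. Let $C$ be a completed algebraic closure of $K(S,T)$ with respect to $|\cdot|_r$. We choose compatible systems of $p$-power roots of $S$ and of the $T_i$ in $C$, we let $G$ denote the group of continuous $K$-automorphisms of $C$ that fix all of these roots, and we let $\chi\colon G\rightarrow\bZ_p^*$ denote the cyclotomic character.

\begin{lem}\label{axtatelem}
For every integer $j\neq0$, there is a constant $c_j\geq1$, depending only on $K$ and $j$, such that
\[
|x|\,\leq\,c_j\sup_{\gamma\in G}|\chi(\gamma)^j\gamma(x)-x|\qquad\textup{for all }x\in C\;.
\]
\end{lem}
\begin{proof}
The field $K_\infty=K(\mu_{p^\infty})$ is a totally ramified $\bZ_p$-extension of a finite extension of $K(\mu_p)$; let $\gamma_0$ be a topological generator of its group. The unit $\chi(\gamma_0)^j$ is congruent to $1$ modulo $p$, and it is not a root of unity. By \cite{Tat} Proposition 7, the operator $\chi(\gamma_0)^j\gamma_0-1$ has a continuous inverse on the completion of $K_\infty$. Thus there is a constant $c\geq1$ such that
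\begin{equation}\label{tateeq}
|y|\,\leq\,c\,|\chi(\gamma_0)^j\gamma_0(y)-y|
\end{equation}
for all $y\in K_\infty$.

If $b$ is algebraic over $K$ with $|b|=r$, then the residues of $S/b,T_1,\ldots,T_e$ are algebraically independent over $\ol{k}$, and so are their roots. Hence the absolute value of $C$ restricts to the Gauss norm on $K_\infty[S^{1/p^\infty},T^{1/p^\infty}]$. We let $\gamma_0$ act on this ring via the coefficients. This action is isometric, and (\ref{tateeq}) remains true, with the same constant. Every element of the fraction field has a denominator with coefficients in $K$, as one sees by multiplying the conjugates of a given denominator. So (\ref{tateeq}) holds on the fraction field and on its closure $L$ in $C$. We extend $\gamma_0$ from $L$ to an element of $G$.

Now let $x\in C$, and let $\mu$ be the supremum in the statement. The continuous $L$-automorphisms of $C$ lie in $G$ and in the kernel of $\chi$, so they move $x$ by at most $\mu$. By Ax's theorem (\cite{Ax} Proposition 1), which extends to $C$ by continuity, we have $\dist(x,L)\leq|p|^{-2}\mu$. Let us choose $y\in L$ with $|x-y|\leq|p|^{-3}\mu$. Then the right hand side of (\ref{tateeq}) is at most $c|p|^{-3}\mu$, and we may take $c_j=c|p|^{-3}$.
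\end{proof}

\begin{cor}\label{orthcor}
Let $H$ be a normed $C$-vector space with an isometric semilinear action of $G$. Let $v_1,\ldots,v_n$ be a basis of $H$ such that $\gamma(v_i)=\chi(\gamma)^{j_i}v_i$, for integers $j_i$ with $j_i\neq j_n$ whenever $i<n$. Then
\[
|v_n|\,\leq\,\Bigl(\prod_{i<n}c_{j_i-j_n}\Bigr)\cdot\dist(v_n,Cv_1+\cdots+Cv_{n-1})\;.
\]
\end{cor}
\begin{proof}
We may assume that $n>1$. For $x\in C$ and $v=v_n-xv_1$, we have
\[
v-\chi(\gamma)^{-j_n}\gamma(v)\,=\,\bigl(\chi(\gamma)^{j_1-j_n}\gamma(x)-x\bigr)v_1\;.
\]
The left hand side has norm at most $|v|$. By Lemma \ref{axtatelem}, $|xv_1|\leq c_{j_1-j_n}|v|$, and therefore $|v_n|\leq c_{j_1-j_n}|v|$. Thus $|v_n|\leq c_{j_1-j_n}\dist(v_n,Cv_1)$. We conclude by induction, applied to $H/Cv_1$ with its quotient norm.
\end{proof}

\subsection{The three circles theorem}

Let $\delta\in R\langle T\rangle$ be a multiple of $T_1\cdots T_e$ with nonzero reduction. Let $r_0<r_1<r_2<1$ be elements of $\sqrt{|K^*|}$, let us write $r_1=r_0^{1-a}r_2^a$, and let us consider the affinoid subdomain
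\[
V\,=\,\{r_0\leq|S|\leq r_2\,,\;|\delta|=1\}\,\subseteq\,P\;.
\]
It contains the points $\eta_r$ for $r_0\leq r\leq r_2$. Laurent expansion in $S$ shows that these points are norms on $\sO(V)$, and that every $g\in\sO(V)$ satisfies
\begin{equation}\label{hadamardeq}
|g|_{r_1}\,\leq\,|g|_{r_0}^{1-a}\,|g|_{r_2}^a\;.
\end{equation}

\begin{thm}\label{circlesthm}
Let $\bW$ be a de Rham $\bZ_p$-local system on $V$ with top line $\sN$. Then every section $\sigma\in\Gamma(V,\sN)$ satisfies
\[
\|\sigma\|(\eta_{r_1})\,\leq\,c\cdot\|\sigma\|(\eta_{r_0})^{1-a}\cdot\|\sigma\|(\eta_{r_2})^a\;,
\]
where $c$ depends only on $K$ and on the ranks of the bundles $\sE^j$, $j\in\bZ$.
\end{thm}
\begin{proof}
Let $V_1\rightarrow V$ be the pro-finite \'etale cover obtained by extracting all $p$-power roots of the units $S,T_1,\ldots,T_e$. For each of these coordinates $z$, the section $z-[z^\flat]$ of $\Fil^1\OB^+_\dR$ over $V_1$ is mapped to $dz$ by the connection. These sections split (\ref{faltingseq}). Sending them to zero, we obtain a retraction of graded $\hO$-algebras
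\[
\varepsilon\colon\sB\longrightarrow\bigoplus_j\hO(j)
\]
over $V_1$. It maps a section $u$ of $\sE^j$ to a section $\varepsilon(u)$ of $\bW\otimes\hO(j)$. By base change of (\ref{compeq}) along $\varepsilon$, a homogeneous basis of $\bigoplus_j\sE^j$ is mapped to a basis of $\bW\otimes\hO$, up to the Tate twists.

Let $r\in\{r_0,r_1,r_2\}$, and let $x$ be a $C$-valued point of $V_1$ above $\eta_r$, that is, a choice of roots as in the previous subsection. We claim that
\begin{equation}\label{sandwicheq}
\|\sigma\|(\eta_r)\,\leq\,|\varepsilon(\sigma)(x)|\,\leq\,c\,\|\sigma\|(\eta_r)\;.
\end{equation}
By linearity, we may assume that $\sigma$ generates $\sN$ at $\eta_r$. Let $u_1,\ldots,u_n$ be a homogeneous basis of $\bigoplus_j\sE^j$ at $\eta_r$, with $u_n=\sigma$ and with $u_i$ of degree $w_i$. Then $w_i<w_n$ for $i<n$. The group $G$ fixes $x$, so it fixes the values $\varepsilon(u_i)(x)$. Trivializing $\bZ_p(1)$, we obtain a basis $v_1,\ldots,v_n$ of $\bW_x\otimes C$ such that $G$ acts on $v_i$ via $\chi^{-w_i}$.

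The pairing between $\bW\otimes\sB$ and $\bW^\vee\otimes\sB$ satisfies $\langle u_n,\sigma^\vee\rangle=1$ and $\langle u_i,\sigma^\vee\rangle=0$ for $i<n$. Since $\varepsilon$ fixes $\sigma^\vee$, the linear form $\sigma^\vee(x)$ is the last member of the basis dual to $v_1,\ldots,v_n$. Consequently,
\[
\|\sigma\|(\eta_r)\,=\,|\sigma^\vee(x)|^{-1}\,=\,\dist(v_n,Cv_1+\cdots+Cv_{n-1})\;.
\]
Now (\ref{sandwicheq}) follows from Corollary \ref{orthcor}, with $c=\prod_{i<n}c_{w_n-w_i}$.

Let $U\rightarrow V_1$ be obtained by first adjoining $\mu_{p^\infty}$ and then trivializing $\bW$. The first step yields a rational subset of a perfectoid polydisc. Hence $U=\varprojlim U_\alpha$ is affinoid perfectoid, with $U_\alpha$ finite \'etale over $V$, and $\hO(U)$ is the completion of $\varinjlim\sO(U_\alpha)$ for the supremum norm, cf.\ \cite{Sch} Lemmas 4.5, 4.6 and 4.10. For $g\in\hO(U)$, let $|g|_r$ denote the supremum of $|g|$ over the points above $\eta_r$. If $g\in\sO(U_\alpha)$ has the characteristic polynomial $\xi^m+b_1\xi^{m-1}+\cdots+b_m$ over $\sO(V)$, then $|g|_r=\max_i|b_i|_r^{1/i}$. So (\ref{hadamardeq}) holds for $g$, and by continuity it holds on all of $\hO(U)$. We apply it to the coordinates of $\varepsilon(\sigma)$ with respect to a basis of $\bW(w_n)$ over $U$, and we conclude by (\ref{sandwicheq}).
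\end{proof}

\subsection{The Griffiths bundle}

Let $X$ be a smooth connected quasi-projective $K$-variety, and let $\ol{X}$ be a smooth projective compactification whose boundary is a strict normal crossings divisor. Let $\bL$ be a de Rham $\bZ_p$-local system on $X$. It extends to a Kummer \'etale local system on $\ol{X}^\an$, cf.\ \cite{DLLZ2} Corollary 6.3.4.

We use the following result of Diao, Lan, Liu and Zhu (\cite{DLLZ} Theorem 1.7). The direct image $D_{\dR,\log}(\bL)$ of $\bL\otimes\OB_{\dR,\log}$ on $\ol{X}^\an$ is a filtered vector bundle with locally free graded pieces and with a logarithmic connection. It is the canonical extension of $D_\dR(\bL)$, that is, the unique extension whose residues have rational eigenvalues in $[0,1)$. By GAGA it is algebraic.

Let $m_i$ be the rank of $\Fil^iD_{\dR,\log}(\bL)$. We set
\[
\lambda=\bigotimes_i\det\Fil^iD_{\dR,\log}(\bL)\;,\qquad\bW=\bigotimes_i\textstyle\bigwedge^{m_i}\bL\;,
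\]
where $i$ runs through the integers with $0<m_i<\operatorname{rk}\bL$. The line bundle $\lambda$ on $\ol{X}$ is the \emph{Griffiths bundle} of $\bL$. The top graded piece of $\bigwedge^{m_i}D_\dR(\bL)$ is $\det\Fil^i$. Hence $\bW$ has top line $\lambda|_X$, in some degree $w$, and the powers of $\lambda$ carry Hodge-Tate norms over $X^\an$.

\begin{lem}\label{infinitylem}
Let $Z\subseteq\ol{X}$ be a closed subscheme, let $l\geq1$, and let $F\in\Gamma(Z,\lambda^l)$. Then $\|F\|$ is bounded on the Berkovich space of $Z\cap X$.
\end{lem}
\begin{proof}
We cover $\ol{X}^\an$, in the \'etale topology, by finitely many affinoids which have toric charts and on which the graded pieces of $D_{\dR,\log}(\bL)$ are free. It suffices to bound the norm of one generator $\sigma$ of $\lambda$ on such an affinoid. We form $\sigma$ from exterior products of a basis adapted to the filtration. It then defines a section of $\bW\otimes\gr^w\OB_{\dR,\log}$.

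Over the perfectoid pro-Kummer \'etale cover attached to the chart, $\gr^w\OB_{\dR,\log}$ is the module of polynomials with coefficients in $\hO(w)$ in variables attached to the coordinates, cf.\ \cite{DLLZ} Section 2.3. Let $\sigma_0$ be the constant term of $\sigma$. It is a section of $\bW\otimes\hO(w)$ over a quasi-compact object, so it is bounded. Away from the boundary we have $\langle\sigma,\sigma^\vee\rangle=1$, and $\sigma^\vee$ is a constant polynomial. It follows that $\langle\sigma_0,\sigma^\vee\rangle=1$, so that $\|\sigma\|=|\sigma^\vee|^{-1}\leq|\sigma_0|$.
\end{proof}

\begin{defi}\label{positivedefi}
We say that $\bL$ is \emph{positive} if $\ol{X}$ can be chosen such that $\lambda$ is big on every integral closed subvariety of $\ol{X}$ that meets $X$. A smooth quasi-projective $K$-variety is called \emph{period-finite} if it has a surjective finite \'etale cover whose connected components carry positive de Rham $\bZ_p$-local systems.
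\end{defi}

We will only use bigness in the following form: if $\lambda$ is big on $Z$, then every rational function on $Z$ is a quotient of two sections of a positive power of $\lambda|_Z$.

\section{The boundedness theorem}

We allow the given morphism to lift to $X$ only after a finite \'etale base change. The finite \'etale cover is a morphism of rigid spaces, and it is not assumed to come from a finite $A$-algebra.

\begin{thm}\label{mainthm}
Let $X$ be period-finite, let $q\colon X\rightarrow M$ be a morphism to a quasi-projective $K$-scheme, and let $Y=\sSp A$ be a reduced semi-affinoid $K$-space. Let $f\colon Y^\rr\rightarrow M^\an$ be a morphism whose pullback to some surjective finite \'etale cover $Y'$ of $Y^\rr$ lifts to a morphism $f'\colon Y'\rightarrow X^\an$. Then $f$ is bounded.
\end{thm}
\begin{proof}
\emph{Reductions.} The hypothesis is stable under base change in $Y$. By Lemma \ref{criterialem} (iii), we may replace $A$ by the factors of its normalization. By Proposition \ref{noetherprop} and Lemma \ref{criterialem} (i) and (ii), we may then assume that $A$ is a normal domain which is a finite extension of $\Lambda_K$. We replace $X$ by a finite \'etale cover, $Y'$ by its pullback, and both by connected components. Then $Y'$ is normal and connected, it still surjects onto $Y^\rr$, and $X$ carries a positive local system. Let $\ol{X}$, $\lambda$ and $\bW$ be as above, and let $n$ be the degree of the finite morphism $\nu\colon Y'\rightarrow P$.

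We embed $M$ into $\bP^N_K$ such that $f^*x_0\neq0$. By Lemma \ref{criterialem} (iv), it suffices to show that each of the meromorphic functions $h=f^*(x_i/x_0)$ on $Y^\rr$ lies in $\Frac A$.

Let $Z\subseteq\ol{X}$ be the Zariski closure of the image of $f'$. It is integral, since $Y'$ is reduced and irreducible. As $\lambda|_Z$ is big, there are $l\geq1$ and $F_0,F_1\in\Gamma(Z,\lambda^l)$, with $F_0\neq0$, such that $q^*(x_i/x_0)=F_1/F_0$ on $Z$. We use the same letters for the pullbacks of these sections to $Y'$. Then $F_0$ vanishes on no open subset of $Y'$, and $h$ pulls back to $F_1/F_0$. By Lemma \ref{infinitylem}, the norms $\|F_0\|$ and $\|F_1\|$ are bounded on $Y'$ by a constant $B$.

The characteristic polynomial of $F_1/F_0$ with respect to $\nu$ has meromorphic coefficients on $P$. By Lemma \ref{lazardlem}, it has the form
\[
g_n^{-1}\,(g_n\xi^n+\cdots+g_1\xi+g_0)\;,
\]
where the $g_j\in\sO(P)$ have no common zero in codimension one and where $g_n\neq0$. We will show that the $g_j$ lie in $\Lambda_K$.

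\emph{Descent to a half-open annulus.} Since $K$ has characteristic zero, there is a $\Delta\in\Lambda\setminus\pi\Lambda$ such that $A[1/\Delta]$ is \'etale over $\Lambda_K[1/\Delta]$. Let us write $\Delta=\sum_j\Delta_jS^j$, and let $m$ be minimal such that $\Delta_m\in R\langle T\rangle$ has nonzero reduction. We set $\delta=T_1\cdots T_e\Delta_m$, and we choose $r_0<1$ in $\sqrt{|K^*|}$ such that $r_0^m>|\pi|$. On
\[
V\,=\,\{r_0\leq|S|<1\,,\;|\delta|=1\}
\]
the term $\Delta_mS^m$ strictly dominates all other terms of $\Delta$. Hence $\nu$ is finite \'etale over $V$.

The orderings of the fibers of $\nu$ form a torsor over $V$ under the symmetric group. On this torsor, $f'$ induces morphisms $f_1,\ldots,f_n$ to $X^\an$, and the local system $\bigotimes_jf_j^*\bW^{\otimes l}$ is equivariant. It descends to a de Rham $\bZ_p$-local system on $V$ with top line $\sN=\Nm_\nu(f'^*\lambda^l)$. Let us write
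\[
\Nm_\nu(F_0\,\xi-F_1)\,=\,\sum_{j=0}^nG_j\,\xi^j\;,\qquad G_j\in\Gamma(V,\sN)\;.
\]
Hodge-Tate norms being multiplicative, we have $\|G_j\|\leq B^n$. The left hand side is the product of $\Nm_\nu(F_0)$ with the characteristic polynomial of $F_1/F_0$. So $G_j=g_j\sigma$, where $\sigma=\Nm_\nu(F_0)/g_n$ is a nonzero meromorphic section of $\sN$. The section $\sigma$ is analytic wherever some $g_j$ does not vanish. Since $V$ is normal, it is analytic everywhere. We have thus found a nonzero $\sigma\in\Gamma(V,\sN)$ such that
\begin{equation}\label{producteq}
\max_j|g_j|_r\cdot\|\sigma\|(\eta_r)\,\leq\,B^n\qquad(r_0\leq r<1)\;.
\end{equation}

\emph{The estimate.} The numbers $\|\sigma\|(\eta_r)$ are positive, because $\eta_r$ lies in no proper closed analytic subset of $V$. Let us fix $r_1\in\sqrt{|K^*|}$ with $r_0<r_1<1$. For $r\in\sqrt{|K^*|}$ with $r_1<r<1$, we write $r_1=r_0^{1-a}r^a$. Then $a$ lies between $1$ and the positive number $\log(r_1/r_0)/\log(1/r_0)$. Theorem \ref{circlesthm} gives
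\[
\|\sigma\|(\eta_r)^a\,\geq\,c^{-1}\cdot\|\sigma\|(\eta_{r_1})\cdot\|\sigma\|(\eta_{r_0})^{a-1}\;,
\]
with $c$ independent of $r$. So $\|\sigma\|(\eta_r)$ is bounded away from zero as $r$ tends to $1$ in $\sqrt{|K^*|}$. By (\ref{producteq}), all $g_j$ lie in $\Lambda_K$.

It follows that the meromorphic function $g_nh$ on $Y^\rr$ is integral over $\Lambda_K$. It is thus analytic, $Y^\rr$ being normal, and it is bounded. By de Jong's theorem it lies in $A$, and so $h\in\Frac A$.
\end{proof}

\begin{cor}\label{maincor}
Let $X$ be period-finite.
\begin{enumerate}
\item If $A$ is a reduced semi-affinoid $K$-algebra, then $X(A)=\Hom((\sSp A)^\rr,X^\an)$.
\item If $Y$ is a reduced uniformly rigid $K$-space, then every morphism $Y^\rr\rightarrow X^\an$ is induced by a unique morphism $Y\rightarrow(X^\an)^\ur$.
\end{enumerate}
\end{cor}
\begin{proof}
Statement (i) is the case $M=X$ of Theorem \ref{mainthm}. Since $\rr$ is faithful, (ii) is local on $Y$. Zariski coverings of semi-affinoid spaces are admissible, cf.\ \cite{Kap} Section 2.3.3. By (i), we may therefore assume that $Y=\sSp A$ and that the given morphism comes from a morphism of $\Spec A$ to an affine open subscheme $U\subseteq X$. After scaling, a finite system of generators of $\sO(U)$ becomes power-bounded in $A$. By the universal property of free semi-affinoid algebras (\cite{Kap} Section 2.2.3), the homomorphism $\sO(U)\rightarrow A$ extends to the algebra of an affinoid subdomain $U'\subseteq U^\an$. We obtain the desired morphism $Y\rightarrow(U')^\ur\rightarrow(X^\an)^\ur$.
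\end{proof}

\begin{cor}\label{blowupcor}
Let $X$ be period-finite and open in the generic fiber of a projective $R$-scheme $\sX$, and let $\fY$ be a reduced flat formal $R$-scheme of locally ff type. For every morphism $f\colon\fY^\rig\rightarrow X^\an$, there are an admissible blowup $\fY'\rightarrow\fY$ and a morphism $\fY'\rightarrow\widehat{\sX}$ inducing $f$.
\end{cor}
\begin{proof}
We embed $\sX$ into $\bP^N_R$. By Corollary \ref{maincor}, the kernel of $\sO^{N+1}\rightarrow f^*\sO(1)$ comes from a coherent submodule on the uniformly rigid generic fiber $\fY^\urig$. By \cite{Kap} Theorem 3.5, this submodule extends to a coherent submodule of $\sO_\fY^{N+1}$ with $R$-flat quotient $\sQ$. On each affine open subset, $\sQ$ becomes invertible after inverting $\pi$. Hence its first Fitting ideal locally contains a power of $\pi$. Let $\fY'$ be the blowup in this ideal. By \cite{RG} I.5.4.3, the pullback of $\sQ$ to $\fY'$ is invertible modulo $\pi$-torsion. This invertible quotient of $\sO_{\fY'}^{N+1}$ defines a morphism to the completion of $\bP^N_R$ with generic fiber $f$. It factors through $\widehat{\sX}$ because $\fY'$ is flat.
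\end{proof}

\section{Moduli spaces}

\subsection{Shimura varieties and period maps}

When we speak of the period map of a family over $K$, we mean that of a complex family obtained by descending it to a finitely generated subfield and embedding that subfield into $\bC$.

\begin{prop}\label{examplesprop}
The following $K$-varieties $X$ are period-finite:
\begin{enumerate}
\item a Shimura variety of neat level, for any embedding of its reflex field into $K$;
\item a smooth quasi-projective variety carrying a smooth projective family whose period map, in some cohomological degree, has discrete fibers.
\end{enumerate}
\end{prop}
\begin{proof}
We use the following form of a positivity theorem of Griffiths, cf.\ \cite{Bru} Proposition 2.4. Consider a polarizable variation of Hodge structures on the complement of a normal crossings divisor in a smooth projective complex variety. If its local monodromy is unipotent and if its period map has discrete fibers, then the augmented base locus of the Griffiths bundle of its canonical extension lies in the boundary. This conclusion is insensitive to extensions of the ground field, and it implies bigness on all subvarieties that are not contained in the boundary. So it suffices to find, on a finite \'etale cover of $X$, a de Rham local system $\bL$ such that the filtered connection $D_\dR(\bL)$ underlies such a variation.

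In case (i), we take the local system attached to a stable lattice in the Lie algebra of the adjoint group. Over the completion of the reflex field, it is de Rham by \cite{LZ} Theorem 1.2, and by \cite{DLLZ} Theorem 1.5 its filtered connection is the usual automorphic one. Both statements persist over $K$, by pulling back the comparison isomorphism. The period map is an immersion, and the local monodromy is unipotent because the level is neat.

In case (ii), we take the relative $p$-adic cohomology modulo torsion. It is de Rham, and $D_\dR(\bL)$ is the relative de Rham cohomology with its Hodge filtration, cf.\ \cite{Sch} Theorem 8.8. The local monodromy is quasi-unipotent, so it becomes unipotent on the cover that trivializes $\bL/p^2\bL$.
\end{proof}

By a polarized abelian scheme or a smooth proper curve over a rigid space, we mean an analytic family which is algebraic of the stated kind over the members of an admissible affinoid covering.

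\begin{cor}\label{abeliancor}
Let $A$ be a reduced semi-affinoid $K$-algebra. Consider a polarized abelian scheme or a smooth proper curve of genus at least $2$ over $(\sSp A)^\rr$, with constant numerical invariants.
\begin{enumerate}
\item If it is equipped with a full level $N$ structure, $N\geq3$, then it is induced by a family of the same kind over $\Spec A$, which is unique up to unique isomorphism.
\item In any case, its classifying morphism to the coarse moduli space is bounded.
\end{enumerate}
\end{cor}
\begin{proof}
The fine moduli spaces of level $N$ are smooth and quasi-projective. They are period-finite by Proposition \ref{examplesprop} (ii), where for curves we use the Torelli theorem. So (i) follows from Corollary \ref{maincor}. For (ii), we apply Theorem \ref{mainthm} to the projection from the fine moduli space to the coarse one, with $Y'$ the space of level structures on the given family.
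\end{proof}

\subsection{Rapoport-Zink spaces}

Let now $k=\ol{\mathbb{F}}_p$. For a $p$-divisible group $\mathbb{X}$ over $k$, let $\fM(\mathbb{X})$ denote the base change to $R$ of the formal scheme of deformations of $\mathbb{X}$ by quasi-isogeny, cf.\ \cite{RZ} Theorem 2.16. It is of locally ff type. The spaces of EL and PEL type are closed in finite products of such formal schemes, and a finite product is closed in the formal scheme attached to the product group, cf.\ \cite{RZ} Proposition 2.9 and the proof of Theorem 3.25.

\begin{thm}\label{rzthm}
Let $\fM\subseteq\fM(\mathbb{X})$ be a closed formal subscheme, and let $\fY$ be a normal flat formal $R$-scheme of locally ff type. Every morphism $f\colon\fY^\rig\rightarrow\fM^\rig$ is induced by a morphism $\fY'\rightarrow\fM$, where $\fY'$ is the normalization of an admissible blowup of $\fY$.
\end{thm}
\begin{proof}
The group $\mathbb{X}\times\mathbb{X}^\vee$ has a natural principal polarization. Every symmetric Newton polygon is that of a principally polarized abelian variety (cf.\ \cite{Oor}), and polarized isocrystals over $k$ are classified by their Newton polygons. Hence, sending a $p$-divisible group to its product with its dual and applying the uniformization morphism of \cite{RZ} Chapter 6, we obtain a morphism
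\[
\Theta\colon\fM\longrightarrow\widehat{\sA}\;.
\]
Here $\sA$ is the $R$-scheme of principally polarized abelian varieties of the appropriate dimension, with a level $N\geq3$ prime to $p$. By the Serre-Tate theorem and the rigidity of quasi-isogenies, $\Theta$ is formally unramified. In particular, its fibers are discrete.

We apply Corollary \ref{blowupcor} to $\Theta^\rig\circ f$ and to a projective compactification of $\sA$. After replacing $\fY$ by a normalized admissible blowup, $\Theta^\rig\circ f$ extends to a morphism $g$ on $\fY$. All closed points of $\fY$ are specializations, so $g$ takes values in $\widehat{\sA}$. We claim that now $f$ extends to $\fY$. Extensions being unique, we may assume that $\fY=\Spf\ul{A}$ for a normal domain $\ul{A}$.

Let $y\in\fY$ be a closed point. Its tube in $\fY^\rig$ is connected, by de Jong's theorem for the completed local ring at $y$. It is mapped by $f$ to the tube of the discrete closed set $\Theta^{-1}(g(y))$, which is the disjoint union of the tubes of its points. So it is mapped to the tube of a single closed point $\varphi(y)\in\fM$.

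Let us show that the map $\varphi$ is continuous. Let $I$ be the biggest ideal of definition of $\ul{A}$. For each minimal prime of $I$, we choose a discrete valuation $v$ of $\Frac\ul{A}$ that is centered at this prime. We take $m$ so large that $m\,v(I)>v(\pi)$ for all of these valuations. They are then positive on the ideal of $\ul{A}[I^m/\pi]$ generated by $I^m/\pi$, so the intersection of this ideal with $\ul{A}$ lies in $I$. Hence the projection $\ul{A}\rightarrow\ul{A}/I$ extends to $\ul{A}[I^m/\pi]$. In other words, if $\fV$ is the formal spectrum of the $\pi$-adic completion of this ring, then $\fV_\red\rightarrow\fY_\red$ has a section.

The formal scheme $\fV$ is of topologically finite type, and $\fV^\rig$ is an affinoid subdomain of $\fY^\rig$. By the construction of $\fM^\rig$ and by Raynaud's theorem, the restriction of $f$ to it extends to a morphism $\fV'\rightarrow\fM$ on an admissible blowup $\fV'$ of $\fV$. This morphism sends every closed point above $y$ to $\varphi(y)$. The preimage of our section in $\fV'_\red$ is proper and surjective over $\fY_\red$. It follows that $\varphi$-preimages of closed sets are closed.

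After shrinking $\fY$, we may thus assume that $\varphi$ has its image in an affine open subset $\fU\subseteq\fM$. Then $f$ factors through $\fU^\rig$, and by de Jong's theorem it induces a homomorphism $\sO(\fU)\rightarrow\ul{A}$. This homomorphism is continuous by \cite{Kap} Lemma 2.1, and it defines the desired extension.
\end{proof}

\section{The role of the hypotheses}\label{countersec}

In the following examples, $A=R[[S]][1/\pi]$, and $u$ is an unbounded analytic function on the open unit disc. Then $u$ is transcendental over $\Frac A$. Indeed, otherwise $au$ would be integral over $A$, hence bounded, for some nonzero $a\in A$. This is impossible, since $|au|_r=|a|_r|u|_r$ and since $|a|_r$ is nondecreasing.

\begin{example}
The domain has to be reduced. Let $X$ be any quasi-projective variety with a nonzero tangent vector $v$ at a $K$-rational point $x$. Then $x+\epsilon uv$ is a morphism from $(\sSp A[\epsilon]/(\epsilon^2))^\rr$ to $X^\an$. It is not bounded, because a suitable local coordinate at $x$ pulls back to $\epsilon u$.
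\end{example}

\begin{example}
Corollary \ref{abeliancor} fails over $K=\ol{\mathbb{F}}_p((\pi))$, for $p$ odd. Moret-Bailly \cite{MB} has constructed a non-constant family of principally polarized supersingular abelian surfaces over $\bP^1$. It admits level structures prime to $p$, as $\bP^1$ is simply connected. If its pullback under $u$ were defined over $A$, then some non-constant rational function of $u$ would lie in $\Frac A$.
\end{example}

\begin{example}
The lattice cannot be dispensed with. Via the Gross-Hopkins period morphism, the rational Tate module of the universal deformation of a one-dimensional formal group of height two descends to a de Rham $\bQ_p$-local system on the analytic projective line, cf.\ \cite{dJ2} Section 7. Its filtered connection is the trivial connection with the tautological filtration. Here the top line is $\sO(-1)$, and the lowest graded piece is $\sO(1)$. The morphism to $\bP^1$ defined by $u$ is not bounded, although the period map of this local system is an isomorphism.
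\end{example}

\end{document}
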